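# Distance-regular graphs with bounded smallest eigenvalue

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the 2010 conjecture of Koolen and Bang on geometric distance-regular graphs with fixed smallest eigenvalue. More generally, we classify the distance-regular graphs with diameter at least 3, smallest eigenvalue at least $-M$ and valency at least $M^{41}$, for every integer $M\ge3$. This classification assumes neither geometricity nor $c_2\ge 2$, and it is uniform in the diameter.

## 1. Introduction

Throughout, $\Gamma$ is a distance-regular graph with valency $k$, diameter $D$, intersection numbers $a_i,b_i,c_i$, adjacency matrix $A$ and eigenvalues $k=\theta_0>\dots>\theta_D$; see [BCN]. It is *geometric* if its edges can be partitioned into cliques of order $1-k/\theta_D$.

The Sims–Neumaier theorem [N] says that, with finitely many exceptions, a primitive strongly regular graph with smallest eigenvalue $-m$ is a Latin square graph or a Steiner graph. Koolen and Bang proposed the following analogue for larger diameter.

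**Conjecture** [KB, Conjecture 7.4]. *For fixed $m\ge2$, a geometric distance-regular graph with smallest eigenvalue $-m$, $D\ge3$ and $c_2\ge2$ is a Johnson, Hamming, Grassmann or bilinear forms graph, or its order is bounded by a function of $m$.*

### Previous results

The parameters $\phi_i,\tau_i$ used here are defined in Section 3.

- For fixed $m$, only finitely many non-geometric distance-regular graphs have $k,D\ge3$ and $\theta_D\ge-m$ [KB, BDKM].
- The case $m=2$ is classical [BCN, Theorem 4.2.16]. Bang [B] and Bang and Koolen [BK] settled the conjecture for $m=3$.
- Metsch [Me] treated graphs that are assumed to have classical parameters. Lv and Koolen [LK1] improved his bounds.
- Kivva [Ki] characterized Johnson and Hamming graphs under additional hypotheses, including that $\theta_1$ is close to $b_1$.
- In 2026, Lv and Koolen [LK2] settled the case $\phi_1=\tau_2$. For $2\le\phi_1<\tau_2$ they determined the local graphs, provided $\phi_2$ is small compared with the clique size.
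- For $c_2=1$, finiteness was open even for graphs of order $(s,2)$, that is, graphs that are locally $3K_s$; see [Y] and [BDKM, Remark 10.3].

### New results

**Theorem A.** *A geometric distance-regular graph with smallest eigenvalue $-m$, $D\ge3$, $c_2\ge2$ and $k\ge36m^8$ is a Johnson, Hamming, Grassmann or bilinear forms graph.*

Every graph in the conjecture has $D<m^2$ [KB, Proposition 4.3]. So **the Koolen–Bang conjecture is true**, and the exceptions have at most $(36m^8)^{m^2}$ vertices.

**Theorem B.** *Let $M\ge3$ be an integer. A distance-regular graph with $D\ge3$, $\theta_D\ge-M$ and $k\ge M^{41}$ is one of the following:*

1. *a Johnson, Hamming, Grassmann or bilinear forms graph;*
2. *the collinearity graph of a generalized $2D$-gon of order $(s,1)$, with $D\in\{3,4,6\}$;*
3. *the intersection graph of the $5$-cliques of a strongly regular graph with parameters $(16q^2-12q+1,\,4q,\,3,\,1)$, where $q$ is a square. Its intersection array is $\{5s,4s,4s-16;\,1,1,25\}$ with $s=q-1$.*

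No strongly regular graph as in (3) is known, and we do not decide whether one exists. We have not optimized the exponents.

**Corollary C.** *For each $M$, only finitely many distance-regular graphs with $k,D\ge3$ and $\theta_D\ge-M$ lie outside (1)–(3). For fixed $t\ge2$ with $t\ne4$, only finitely many distance-regular graphs of order $(s,t)$ with $D\ge3$ are not Hamming graphs. Only finitely many distance-regular graphs of order $(s,2)$ have $c_2=1$.*

### Method

Our passage to lines and planes parallels the idea of Hoffman as developed by Koolen, Yang and Yang [KYY]. There, large cliques are treated as new ("fat") vertices, and positive semidefiniteness excludes all but a few local configurations. The graph then becomes the intersection graph of a linear uniform hypergraph.

We use two estimates for Schur squares of Gram matrices. The first produces the lines of $\Gamma$. The second is applied to the lines themselves and limits how two lines can be partly joined (Proposition 4.1).

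For $c_2\ge2$ this yields a second layer of structure, the planes, and the planes force classical parameters. The use of planes goes back to [Me, LK1, LK2]; the new points are that they exist with no assumption on $\phi_2$, and that they determine the whole intersection array. For $c_2=1$, Proposition 4.1 forces a large eigenvalue. We exclude it by an argument modelled on Terwilliger's tree bound [T].

### Quoted results

Besides standard theory, we use the following.

**(Q1)** [KB, Lemma 3.2 and Theorem 5.3]. Let $D\ge2$ and $-m\le\theta_D<1-m$ for an integer $m\ge2$. Then $k<m(a_1+m)$. If $a_1>m^2c_2$, then $\Gamma$ is geometric and $\theta_D=-m$.

**(Q2)** (A weakened form of [LK1, Theorem 1], which refines [Me, Corollary 1.3].) Write $[i]=1+b+\dots+b^{i-1}$. Suppose that $D\ge3$ and that $\Gamma$ has classical parameters, meaning
$$c_i=[i](1+\alpha[i-1]),\qquad b_i=([D]-[i])(\beta-\alpha[i]),$$
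with $b\ge1$ and $0\le\alpha\le b$. Then $\beta<2b(b+2)^2[D]$, or $\Gamma$ is a Johnson, Hamming, Grassmann, bilinear forms or Doob graph, a halved cube, or the Gosset graph.

**(Q3)** (Nonexistence of Moore geometries, due to Bannai–Ito, Damerell, Georgiacodis and Fuglister [BCN, §§6.7–6.8].) A distance-regular graph with valency greater than 2 and array $\{(s+1)t,st,\dots,st;1,\dots,1\}$ has diameter at most 2.

**(Q4)** (Feit–Higman [BCN, §6.5].) A distance-regular graph with array $\{2s,s,\dots,s;1,\dots,1,2\}$, $s\ge2$ and $D\ge3$ is the collinearity graph of a generalized $2D$-gon of order $(s,1)$, and $D\in\{3,4,6\}$.

**(Q5)** [BDKM]. For each $k\ge3$ there are finitely many distance-regular graphs of valency $k$. This is used only for Corollary C.

## 2. Producing the lines

**Proposition 2.1.** *Let $D\ge3$ and $m=\lceil-\theta_D\rceil$. If $k\ge48^4m^{18}$, then $\Gamma$ is geometric and $\theta_D=-m$.*

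*Proof.* By (Q1), $a_1>k/(2m)$. Since $D\ge3$, we have $c_2\le b_1$. So the ball $U$ of radius 2 about a vertex $x$ has at most $3kb_1/c_2$ vertices.

The adjacency matrix of $U$ has trace zero and eigenvalues at least $-m$. Its singular values therefore sum to at most $2m|U|\le T:=6mkb_1/c_2$. The same bound holds for the submatrix $X$ formed by the columns indexed by the neighbours of $x$.

The $k\times k$ matrix $G=X^{\mathsf T}X$ has diagonal entries $k$ and other entries $a_1$ or $c_2$. With $\circ$ the entrywise product,
$$(G-a_1J)\circ(G-c_2J)=cI,\qquad c=(k-a_1)(k-c_2)\ge b_1a_1\ge \frac{b_1k}{2m}.$$
Split off the $\lfloor\sqrt k/2\rfloor$ largest eigenvalues of $G$. This gives $G=G_0+G_1$ with $G_0,G_1\succeq0$ and $\operatorname{rank}G_0\le\sqrt k/2$. The remaining singular values of $X$ are at most $2T/\sqrt k$, so $\operatorname{tr}G_1\le2T^2/\sqrt k$.

By the Schur product theorem,
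$$cI\preceq (G_0\circ G_0+a_1c_2J)+2\,G\circ G_1 .$$
The bracketed matrix has a kernel of dimension at least $k/2$. Taking traces on this kernel gives $ck/2\le2k\operatorname{tr}G_1$, so $c\le8T^2/\sqrt k$. Hence $c_2^2\le576m^3b_1\sqrt k$, and
$$m^2c_2\le24m^{7/2}k^{3/4}\le k/(2m)<a_1 .$$
Now apply (Q1). ∎

## 3. Geometric graphs

In Sections 3–7, $\Gamma$ is geometric with $\theta_D=-m$ and $D\ge3$. We call the vertices *points* and the chosen cliques *lines*, and we write $xy$ for the line through adjacent points $x,y$. Each point is on $m=t+1$ lines, each line has $q=s+1$ points, and $k=ms$. The point–line incidence matrix $N$ satisfies $NN^{\mathsf T}=A+mI$.

The following facts are standard [KB, §§1 and 4].

- If $d(x,L)=i$, then $i\le D-1$. Exactly $\phi_i$ points of $L$ are at distance $i$ from $x$, where $\phi_i$ depends only on $i$. The other $q-\phi_i\ge1$ points are at distance $i+1$.
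- For $d(x,y)=i$, let $[x,y]$ be the set of lines through $x$ at distance $i-1$ from $y$. Its size $\tau_i$ depends only on $i$. We have $\tau_0=0$, $\tau_1=1$, $\tau_D=m$, and $\tau_i<m$ for $i<D$.
- $c_i=\tau_i\phi_{i-1}$ and $b_i=(m-\tau_i)(q-\phi_i)$.

If $y'$ lies on a geodesic from $x$ to $y$, then $[x,y']\subseteq[x,y]$. So the $\tau_i$ are nondecreasing. Put
$$r=\max\{i:\tau_i=1\},\qquad \tau=\tau_{r+1}\ge2,\qquad \phi=\phi_r .$$
A *track* is a walk in which consecutive edges lie on different lines.

**Lemma 3.1.**

*(a) $\phi_i=1$ for $i<r$, and $\phi\le\tau$. In particular, $c_2\ge2$ if and only if $r=1$.*

*(b) If $1\le d(y,\ell)\le r$ for a line $\ell$, then distinct points $z\in\ell$ nearest to $y$ give distinct singletons $[y,z]$.*

*(c) If $x_0,\dots,x_j$ is a track with $1\le j\le r$, and $L\ne x_{j-1}x_j$ is a line through $x_j$, then $d(x_0,x_j)=d(x_0,L)=j$.*

*Proof.* Let $1\le i\le r$, and suppose inductively that $\phi_j=1$ for $j<i$. Then geodesics of length at most $i$ are unique. Let $d(y,\ell)=i$, and suppose that distinct nearest points $z,z'$ have $[y,z]=[y,z']=\{L\}$.

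Choose $w,w'\in L$ with $d(w,z)=d(w',z')=i-1$. Since $\phi_{i-1}=1$, we have $d(w,z')=d(w',z)=i$. If $i=1$, then $L=\ell$, which is absurd. If $i\ge2$, the geodesic from $w$ to $z'$ through $z$ avoids $w'$, while another geodesic passes through $w'$. This contradiction proves (b) at distance $i$.

The $\phi_i$ lines so obtained lie in $[y,z'']$ for any $z''\in\ell$ at distance $i+1$ from $y$. Hence $\phi_i\le\tau_{i+1}$. This completes the induction and proves (a).

For (c), use induction on $j$. If $d(x_0,x_j)=j$, then $x_{j-1}x_j$ is the only line in $[x_j,x_0]$, so $d(x_0,L)=j$. If $j<r$, then $\phi_j=1$, so all other points of $L$ are at distance $j+1$ from $x_0$. ∎

## 4. The key inequality

If $D\ge r+2$, then $2\le\tau<m$, and $\psi:=\phi_{r+1}<q$ is defined.

**Proposition 4.1.** *Let $D\ge r+2$ and $q\ge m^2$. Put $\lambda=\max\{0,\theta_1+m-q\}$. Then*

*(a) $\psi\le12m^2\lambda+6m^2\sqrt q$;*

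*(b) if $r=1$, then $\psi\le6m^{5/2}\sqrt q$.*

*Proof.* Fix a line $\ell$, and let $Y_i$ be the set of points at distance $i$ from it. For each line $L$ put
$$S_L=\{z\in\ell: d(z,L)\le r\},\qquad \sigma_L=|S_L|.$$
We record three facts.

**(F1)** For a point $y$ and $z\in\ell$, the number of lines $L\ni y$ with $z\in S_L$ is $m$, $\tau$ or $0$, according as $d(y,z)\le r$, $d(y,z)=r+1$ or $d(y,z)\ge r+2$.

**(F2)** If $0<\sigma_L<q$, then $L$ has $\sigma_L$ points in $Y_r$ and $q-\sigma_L$ points in $Y_{r+1}$. Indeed, no pair in $L\times\ell$ has distance less than $r$. Counting the pairs at distance $r$ gives $\phi\sigma_L=\phi|L\cap Y_r|$.

**(F3)** If $L$ contains a point $y\in Y_{r+1}$, then $S_L$ consists of points of $\ell$ nearest to $y$, so $\sigma_L\le\psi$. Hence every line has $\sigma_L\le\psi$ or $\sigma_L=q$.

*The vectors.* For distinct $z,z'\in\ell$, let $p$ be the number of points $y$ with $d(z,y)=r$ and $d(z',y)=r+1$. This is an intersection number, and counting triples $(z,z',y)$ gives $qsp=\phi(q-\phi)|Y_r|$.

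Each such $y$ is on $m-\tau$ lines $L$ with $z\in S_L$ and $z'\notin S_L$. Each such line contains $\phi$ such points. So the number of these lines is $\rho=(m-\tau)p/\phi$, independently of $z,z'$.

Let $F=m|Y_r|$ be the number of flags $(y,L)$ with $y\in Y_r\cap L$. Then
$$\rho s=\frac{(m-\tau)(q-\phi)}{mq}\,F\le F. \tag{1}$$

Put $v_L=\mathbf 1_{S_L}-(\sigma_L/q)\mathbf 1\in\mathbb R^\ell$ and $w_L=\|v_L\|^2=\sigma_L(q-\sigma_L)/q$. The matrix $\sum_L\mathbf 1_{S_L}\mathbf 1_{S_L}^{\mathsf T}$ is $\rho I$ plus a multiple of $J$. Thus $\sum_Lv_Lv_L^{\mathsf T}=\rho(I-J/q)$, and
$$\sum_Lw_L=\rho s,\qquad\sum_{L,L'}\langle v_L,v_{L'}\rangle^2=\rho^2s. \tag{2}$$
Let $w$ be the average of $w_L$ over the $F$ flags. By (F2), $Fw=\sum_L\sigma_Lw_L$.

*A lower bound on $w$.* For $y\in Y_{r+1}$, (F1) gives $\sum_{L\ni y}\sigma_L=\tau\psi$. By (F2), (F3) and Cauchy–Schwarz,
$$qFw=\sum_{y\in Y_{r+1}}\sum_{L\ni y}\sigma_L^2\ \ge\ \frac{\tau\psi}{m}\sum_{y\in Y_{r+1}}\sum_{L\ni y}\sigma_L=\frac{\tau\psi}{m}\,q\sum_Lw_L .$$
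We have $\tau(m-\tau)\ge m-1\ge2m/3$ and $q-\phi\ge q/2$. So (1) and (2) give
$$\psi\le3mw. \tag{3}$$
If $w<m^2/2$, both assertions follow from (3). Assume $w\ge m^2/2$.

*An upper bound on $w$.* Let $Q$ be the sum of $\langle v_L,v_{L'}\rangle^2$ over ordered pairs of distinct concurrent lines. Consider a flag $(y,L)$, and let $P$ be the set of the $\phi$ points of $\ell$ nearest to $y$. By (F1),
$$\sum_{L'\ni y}\langle v_L,v_{L'}\rangle=(m-\tau)\langle v_L,\mathbf 1_P\rangle\le(m-\tau)\phi\le m^2/4 .$$
The term $L'=L$ equals $w_L$. So the squares of the other terms sum to at least $\max\{0,w_L-m^2/4\}^2/m$. Summing over the flags and using convexity gives
$$Q\ge \frac{Fw^2}{4m}. \tag{4}$$

If $r=1$, then $p=b_1$ and $\rho\le m^2q$. So $Q\le\rho^2s\le m^2qF$, and (4) gives $w\le2m^{3/2}\sqrt q$. With (3), this proves (b).

For (a), let $n$ be the number of lines and let $B=N^{\mathsf T}N-qI$ be their concurrency matrix. Then $B\preceq(qt/n)J+\lambda I$. The matrix $H=(\langle v_L,v_{L'}\rangle^2)$ is positive semidefinite, and $\operatorname{tr}H=\sum w_L^2\le\sum\sigma_Lw_L=Fw$. Since $\rho\le n$,
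$$Q=\operatorname{tr}(BH)\le\frac{qt}{n}\rho^2s+\lambda Fw\le F(qm+\lambda w).$$
By (4), $w^2\le4m^2q+4m\lambda w$. Hence $w\le4m\lambda+2m\sqrt q$, and (3) gives (a). ∎

## 5. The case $c_2\ge2$: planes

In Sections 5 and 6 we assume $r=1$ and $q\ge36m^7$. Put $b=\tau-1$. By Proposition 4.1(b), $m\psi\le q$.

Call two lines *close* if all distances between their points are at most 2. Since $\psi<q$, this holds if and only if every point of one line is within distance 1 of the other line. Concurrent lines are close.

**Lemma 5.1.** *Let $d(x,\ell)=1$, and let $[x,\ell]$ be the set of lines through $x$ that are close to $\ell$. Then $[x,z]\subseteq[x,\ell]$ for all $z\in\ell$, with equality if $d(x,z)=2$.*

*Proof.* By (F1), $\sum_{L\ni x}(\sigma_L-\phi)=\tau(q-\phi)$, and all terms are nonnegative. Each close line contributes $q-\phi$. By (F3), the other lines together contribute less than $q-\phi$. So $|[x,\ell]|=\tau$.

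If $d(x,z)=2$, then $[x,\ell]\subseteq[x,z]$, and the sizes agree. If $x\sim z$, then $xz$ meets $\ell$ and so is close to it. ∎

**Lemma 5.2.** *Let $W$ be a set of at most $bq(q+m^2)/\phi$ points, and let $\mathcal F$ be a set of lines. Suppose that each point of $W$ is on $\tau$ lines of $\mathcal F$, and that each line of $\mathcal F$ has at most $m$ points outside $W$. Then any two points of $W$ are joined by a path in $W$ along lines of $\mathcal F$.*

*Proof.* Take a line $L\in\mathcal F$ that meets a given component. At least $q-m$ points of $L$ lie in the component. Each of them has at least $b(q-m-1)$ neighbours in the component off $L$. A point off $L$ has at most $\phi$ neighbours on $L$. So the component has at least $b(q-m-1)^2/\phi>|W|/2$ points. ∎

A *block at $x$* is a set $[x,z]$ with $d(x,z)=2$.

**Lemma 5.3.** *Two distinct lines $L_1,L_2$ through $x$ lie in exactly one block $U$ at $x$. The set $\{z: d(x,z)=2,\ [x,z]=U\}$ is connected along lines at distance 1 from $x$.*

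*Proof.* Let $W=\{z:d(x,z)=2,\ L_1,L_2\in[x,z]\}$. Consider pairs $(y_1,y_2)$ with $y_i\in L_i\setminus\{x\}$.

The set $W$ is nonempty. If $\phi=1$, such a pair is nonadjacent and has a common neighbour other than $x$, which lies in $W$. If $\phi\ge2$, some pair is adjacent, and the points of $y_1y_2$ at distance 2 from $x$ lie in $W$.

Each point of $W$ is a common neighbour of $\phi^2$ pairs. There are at most $s^2$ nonadjacent pairs, each with $\tau\phi-(2\phi-1)$ common neighbours outside $L_1\cup L_2$. There are $s(\phi-1)$ adjacent pairs, each with $a_1=s-1+t(\phi-1)\le s+m^2$ common neighbours. Hence
$$\phi^2|W|\le s(s+m^2)\,b\phi .$$

Let $\mathcal F$ consist of the lines that meet $W$ and are at distance 1 from $x$. By Lemma 5.1, $[x,z]$ is constant on the $q-\phi$ points $z$ of such a line that are at distance 2 from $x$. So Lemma 5.2 applies. It follows that $W$ is connected along $\mathcal F$ and that $[x,z]$ is constant on $W$. ∎

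A *plane* is a set
$$\Pi(x,U)=\{w: d(x,w)\le2,\ [x,w]\subseteq U\},$$
where $U$ is a block at $x$.

**Proposition 5.4.** *Two distinct concurrent lines $L,L'$ lie in a unique plane $\langle L,L'\rangle$, and two points at distance 2 lie in a plane. A plane $\Pi$ has diameter 2 and contains every line that meets it twice. Each point of $\Pi$ is on exactly $\tau$ lines of $\Pi$, and has exactly $\phi$ neighbours on each other line of $\Pi$.*

*Proof.* Fix a line $L$, and let $Y$ be the set of points at distance 1 from it. Form a graph $G_L$ on $Y$ by joining two points if they lie on a line close to $L$.

Let $x\in L$. For each $w\in Y$ there is a unique block $U(w)$ at $x$ containing $\{L\}\cup[x,w]$. For every block $U\ni L$ at $x$,
$$\Pi(x,U)=L\cup\{w\in Y:U(w)=U\}.$$
We claim that the fibres of $w\mapsto U(w)$ are the components of $G_L$.

Let $w,w'\in Y$ lie on a line $K$ close to $L$. If $x\in K$, then $[x,w]=[x,w']$. Otherwise $[x,K]$ is a block containing $L$, $[x,w]$ and $[x,w']$, by Lemma 5.1. In both cases $U(w)=U(w')$.

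Conversely, the points of a fibre that are at distance 2 from $x$ are connected in $G_L$, by Lemmas 5.3 and 5.1. If $w\in Y$ is adjacent to $x$, choose $K\in[w,L]$ with $K\ne wx$. Then $K$ joins $w$ in $G_L$ to a point at distance 2 from $x$. This proves the claim.

Consequently the family $\{\Pi(x,U):U\ni L\}$ does not depend on $x\in L$. Apply this along a path of length at most 2 in a plane $\Pi$. It shows that for *every* $w\in\Pi$ we have $\Pi=\Pi(w,U_w)$ for some block $U_w$ at $w$.

The assertions now follow from Lemma 5.3 and the definition of $\Pi(w,U_w)$. For the last one, note that any two lines of $\Pi$ are close. ∎

Counting from one line gives $|\Pi|=q+qbs/\phi\le bq(q+1)/\phi$. So subsets of a plane satisfy the size condition of Lemma 5.2. A line is in at most $m$ planes, and a point is in at most $m^2$ planes.

## 6. The case $c_2\ge2$: classical parameters

Let $y$ be a point at distance $h$ from a plane $\Pi$. For $i=0,1,2$, let $X_i=X_i(y,\Pi)$ be the set of points of $\Pi$ at distance $h+i$ from $y$.

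Each line of $\Pi$ is either *near* (at distance $h$ from $y$) or *far* (at distance $h+1$). All lines of $\Pi$ through a point of $X_0$ are near, and all those through a point of $X_2$ are far. For $z\in X_1$, let $\nu(z)$ be the number of near lines through $z$. Equivalently, $\nu(z)$ is the number of lines of $\Pi$ in $[z,y]$.

Consider the following statements, each about all pairs $(y,\Pi)$ at distance $h$ and all $z\in X_1$:
$$(\mathrm I_h):\ \nu(z)\le1,\qquad\qquad(\mathrm{II}_h):\ \nu(z)\ge1 .$$
Both hold for $h=0$.

**Lemma 6.1.** *Assume $(\mathrm I_h)$, and put $\phi_h^+=\phi+b(\phi_h-1)$. Then $|X_0|=\phi_h\phi_h^+/\phi$, and each far line has exactly $\phi_h^+$ points $z\in X_1$ with $\nu(z)=1$. If also $h\le D-2$ and $(\mathrm{II}_h)$ holds, then $\phi_{h+1}=\phi_h^+$.*

*Proof.* Let $L$ be a near line and $x\in X_0\setminus L$. The $\phi$ neighbours of $x$ on $L$ each lie on two near lines, so they are in $X_0$. Counting edges between $L\cap X_0$ and $X_0\setminus L$ gives $\phi(|X_0|-\phi_h)=\phi_hb(\phi_h-1)$. This is the first claim.

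There are $\phi|X_0|$ edges from $X_0$ to a far line, and a point $z\in X_1$ has $\nu(z)\phi_h$ neighbours in $X_0$. This gives the second claim.

Finally, let $h\le D-2$ and take a geodesic of length $h+2$ from $y$. A plane through its last three points is at distance $h$ from $y$ and has a far line. That line has $\phi_{h+1}$ points in $X_1$. ∎

**Lemma 6.2.** *Let $1\le h\le D-1$, and assume $(\mathrm I_{h-1})$ and $(\mathrm{II}_{h-1})$. Let $d(x,y)=h+1$ and $L\in[x,y]$, and let $x'\in L$ with $d(x',y)=h$. Then $[x,y]$ consists of*

- *the $1+b\tau_h$ lines through $x$ in the planes $\langle L,L'\rangle$, $L'\in[x',y]$; and*
- *$e_h:=\tau_{h+1}-1-b\tau_h$ further lines $L''$, each with $d(y,\langle L,L''\rangle)=h$.*

*Moreover, $(\mathrm I_h)$ holds if and only if $e_h=0$.*

*Proof.* A plane through $L$ is at distance $h-1$ or $h$ from $y$. In the second case it contains no line of $[x',y]$. In the first case $x'\in X_1$ and $x\in X_2$. The plane then contains exactly one line of $[x',y]$, and all its lines through $x$ belong to $[x,y]$. Since $L\notin[x',y]$, this gives the description of $[x,y]$.

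A failure of $(\mathrm I_h)$ is precisely a pair of lines $L,L''\in[x,y]$, with $d(x,y)=h+1$, that span a plane at distance $h$ from $y$. ∎

**Lemma 6.3.** *Assume $(\mathrm I_j)$ for $j\le h$ and $(\mathrm{II}_j)$ for $j<h$. If $d(x,\ell)=h$, and $y\in\ell$ has $d(x,y)=h+1$, then $[x,y']\subseteq[x,y]$ for all $y'\in\ell$.*

*Proof.* This is clear if $d(x,y')=h$ or $h=0$. Otherwise choose a neighbour $x'$ of $x$ with $d(x',\ell)=h-1$. Then $d(x',y)=d(x',y')=h$, so $[x',y]=[x',y']$ by induction on $h$. Lemma 6.2, with $L=xx'$ and $e_h=0$, gives $[x,y]=[x,y']$. ∎

**Proposition 6.4.** *$(\mathrm I_h)$ holds for $h\le D-1$, and $(\mathrm{II}_h)$ holds for $h\le D-2$.*

*Proof.* Let $1\le h\le D-1$, and assume both statements for all smaller indices. By Lemmas 6.1 and 6.2, $\tau_j=[j]$ and $\phi_j=1+(\phi-1)[j]$ for $j\le h$. Since $\phi-1\le b$,
$$\phi_{h-1}\le\phi_h\le1+b\tau_h\le\tau_{h+1}\le m .$$
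Together with Lemma 6.1 and $(\mathrm{II}_{h-1})$, this gives:

$(*)$ If $d(w,\Pi)=h-1$, then $|X_0(w,\Pi)|\le m^2$. For every other point $z\in\Pi$, the set $[z,w]$ contains a line of $\Pi$.

**Step 1: a plane $\Pi$ at distance $h$ from $y$ has at most $m^4$ near lines.**

For each $x\in X_0(y,\Pi)$ choose $\ell_x\in[y,x]$. Fix a line $\ell$ that is chosen, and a point $w\in\ell$ with $d(w,\Pi)=h-1$.

If $\ell_x=\ell$, then Lemma 6.3 at index $h-1$ gives $[x,w]\subseteq[x,y]$. The set $[x,y]$ contains no line of $\Pi$, because $d(y,\Pi)=h$. So by $(*)$, at most $m^2$ points $x$ choose $\ell$. Hence $|X_0(y,\Pi)|\le m^3$, and Step 1 follows.

**Step 2: $(\mathrm I_h)$ holds.**

Otherwise $e_h>0$. Fix $y$ and a line $L$ at distance $h$ from it. Each of the $q-\phi_h$ points of $L$ at distance $h+1$ from $y$ then lies on a line $L''\ne L$ that is near in a plane through $L$ at distance $h$ from $y$. These lines are distinct. By Step 1, $q-m\le m^5$, a contradiction.

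**Step 3: $(\mathrm{II}_h)$ holds if $h\le D-2$.**

Let $d(y,\Pi)=h$, and suppose that $O=\{z\in X_1:\nu(z)=0\}$ is nonempty. By Lemma 6.1, all far lines contain the same number $\phi_{h+1}-\phi_h^+$ of points of $O$, and this number is positive. The plane has more than $q$ lines, so Step 1 gives
$$|O|\ge(q-m^4)/m>m^4 .$$

For each $z\in O$, choose a point $y_z$ at distance 2 from $y$ on a geodesic from $y$ to $z$. Choose a plane $\Pi_z$ containing $y$ and $y_z$.

We have $d(y_z,\Pi)=h-1$. Otherwise this distance is $h-2$, and $(\mathrm{II}_{h-2})$ gives a line of $\Pi$ through $z$ at distance $h-2$ from $y_z$. That line is within distance $h$ of $y$, contrary to $\nu(z)=0$.

Fix a plane $\Pi'$ that is chosen, and a point $w\in\Pi'$ with $d(w,\Pi)=h-1$. Let $z\in O$ have $\Pi_z=\Pi'$. We claim that $z\in X_0(w,\Pi)$.

We have $d(z,\Pi')=h-1$ and $y\in W:=X_2(z,\Pi')$. Consider the lines of $\Pi'$ that are far from $z$. Each is at distance $h$ from $z$ and has $\phi_h\le m$ points outside $W$. By Lemma 5.2, $W$ is connected along these lines. By Step 2, Lemma 6.3 applies at index $h$. It shows that $[z,\cdot\,]$ is constant on $W$, and that $[z,w']\subseteq[z,y]$ for every point $w'$ on one of these lines.

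Suppose that $z\notin X_0(w,\Pi)$. Then $d(z,w)\ge h$. By $(\mathrm I_{h-1})$ and $\tau\ge2$, the point $w$ is on a line of $\Pi'$ far from $z$. Hence $[z,w]\subseteq[z,y]$. By $(*)$, $[z,y]$ then contains a line of $\Pi$, contrary to $\nu(z)=0$. This proves the claim.

So each of the at most $m^2$ planes through $y$ is chosen at most $m^2$ times. Thus $|O|\le m^4$, a contradiction. ∎

**Proof of Theorem A.** Here $r=1$ and $q>36m^7$. Proposition 6.4 and Lemmas 6.1 and 6.2 give
$$\tau_i=[i]\quad(i\le D),\qquad \phi_i=1+(\phi-1)[i]\quad(i\le D-1).$$
So $\Gamma$ has classical parameters with $\alpha=\phi-1\le b$, $\beta=s$ and $[D]=m$.

Since $b+2\le m$, we have $\beta>2m^4\ge2b(b+2)^2[D]$. Doob graphs, halved cubes and the Gosset graph have valency at most $3D^2$, and $3D^2\le3m^2<k$. The theorem follows from (Q2). ∎

## 7. The case $c_2=1$

Now $r\ge2$. Put $g=\lfloor r/2\rfloor$, so that $2g\le r\le3g$.

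**Lemma 7.1.** *Let $m\ge3$ and $q\ge2m$. There are adjacent points $x_0,x_1$, a set $Z$ of at least $q^g/2$ points at distance $r+1$ from $x_0$, and lines $K_z\in[z,x_0]$ for $z\in Z$, with the following properties. Call the lines through $z$ other than $K_z$ "outer".*

*(a) Every outer line is at distance $r$ from $x_1$.*

*(b) Let $L,L'$ be outer lines at distinct points $z,z'\in Z$, and let $j=d(z,z')$. Then $d(z,L')=j$, and $d(w,L')=j+1$ for all $w\in L\setminus\{z\}$.*

*Proof.* Fix a track $x_0,\dots,x_{r+1-g}$, and a line $K$ through its last point other than its last line. Consider all extensions to tracks $x_0,\dots,x_{r+1}$ with $x_{r+2-g}\in K$ and $d(x_0,x_{r+1})=r+1$. By Lemma 3.1(c) there are $(st)^{g-1}(q-\phi)\ge q^g/2$ of them. Let $Z$ be the set of their endpoints, and let $K_z$ be the last line of the extension ending at $z$.

Suppose that two extensions first differ at index $i$. If they use the same line at that step, join their endpoints through the edge $x_ix_i'$. This gives a track of length at most $2g-1$. Otherwise $i\ge r+3-g$, and joining through $x_{i-1}$ gives a track of length at most $2g-2$.

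In both cases the track has length between 1 and $r-1$, and its first and last lines are the last lines of the two extensions. Lemma 3.1(c) now shows that the endpoints are distinct and that (b) holds. Applied to $x_1,\dots,x_{r+1}$, it gives (a). ∎

**Proposition 7.2.** *If $r\ge2$ and $D\ge r+2$, then $q\le2^{33}m^{19}$.*

*Proof.* Suppose that $q>2^{33}m^{19}$. Note that $m\ge3$.

For an eigenvalue $\theta\ne k$, take the standard representation $x\mapsto\hat x$ by unit vectors, with $\langle\hat x,\hat y\rangle=u_{d(x,y)}$. Put $\hat L=\sum_{x\in L}\hat x$ and $\Lambda=\theta+m$. If $d(y,L)=i$, then
$$\langle\hat y,\hat L\rangle=p_i:=\phi_iu_i+(q-\phi_i)u_{i+1}.$$
From $\sum_{L\ni x}\hat L=\Lambda\hat x$ we get $\Lambda u_i=\tau_ip_{i-1}+(m-\tau_i)p_i$.

Put $\varepsilon_i=u_i-u_{i+1}$ for $0\le i\le D-1$, put $\delta_i=p_i-p_{i+1}$ for $0\le i\le D-2$, and put $\delta_{-1}=\delta_{D-1}=0$. In these ranges,
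$$\Lambda\varepsilon_i=\tau_i\delta_{i-1}+(m-\tau_{i+1})\delta_i,\qquad \delta_i=\phi_i\varepsilon_i+(q-\phi_{i+1})\varepsilon_{i+1}. \tag{5}$$
Also $\varepsilon_0=1-\theta/k>0$. Thus $\theta_1+m,\dots,\theta_D+m$ are the eigenvalues of a nonnegative irreducible $D\times D$ matrix, with eigenvectors $(\varepsilon_i)$.

From now on take $\theta=\theta_1$. By Perron–Frobenius all $\varepsilon_i$ are positive, and hence so are $\delta_0,\dots,\delta_{D-2}$.

*The eigenvalue is large.* By (5), $\Lambda\varepsilon_{r+1}\ge\tau\delta_r\ge2(q-\psi)\varepsilon_{r+1}$. With Proposition 4.1(a), this gives
$$\lambda\ge q-2\psi\ge q-24m^2\lambda-12m^2\sqrt q .$$
Hence $\Lambda-q=\lambda\ge q/(30m^2)$.

*The $\delta_i$ decay slowly.* For $0\le i<r$, (5) gives
$$\Lambda\delta_i\le\Lambda\varepsilon_i+s\Lambda\varepsilon_{i+1}\le\delta_{i-1}+(s+t)\delta_i+st\,\delta_{i+1}.$$
If $\delta_{i-1}\le32m^3\delta_i$, which is true for $i=0$, then
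$$qm\,\delta_{i+1}\ge\Big(\frac q{30m^2}-m-32m^3\Big)\delta_i\ge\frac{q}{32m^2}\,\delta_i .$$
By induction, $\delta_0\le(32m^3)^r\delta_r$.

*Bessel's inequality.* Take $Z$ from Lemma 7.1. Since $2\le\tau<m$, each $z\in Z$ has outer lines $L_z\in[z,x_0]$ and $L_z'\notin[z,x_0]$. Put $f_z=\hat L_z-\hat L_z'$.

By Lemma 7.1(b) these vectors are pairwise orthogonal, and $\|f_z\|^2=2s\delta_0$. By Lemma 7.1(a), $\langle\hat x_0-\hat x_1,f_z\rangle=\delta_r$. Finally, $\|\hat x_0-\hat x_1\|^2=2\varepsilon_0=2t\delta_0/\Lambda$. Bessel's inequality gives
$$\frac{q^g}{2}\le|Z|\le\frac{4st}{\Lambda}\Big(\frac{\delta_0}{\delta_r}\Big)^2\le4m(32m^3)^{6g}.$$
So $q\le8m(32m^3)^6=2^{33}m^{19}$, a contradiction. ∎

**Proposition 7.3.** *If $r\ge2$, $D=r+1$ and $q>m^{10}$, then $\Gamma$ is as in Theorem B(2) or (3).*

*Proof.* Here $\tau=m$, and every point is within distance $r$ of every line. Let $\partial$ be the distance in the concurrency graph on the $n$ lines. Fix a line $\ell$, with $Y_i$ as before. Say that $L$ has *level* $\partial(\ell,L)$. Lemma 3.1 gives the following.

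- A point of $Y_i$ is on $\phi_i$ lines of level $i$ and on $m-\phi_i$ lines of level $i+1$.
- For $1\le i\le r$, a line of level $i$ has one point in $Y_{i-1}$ and $s$ points in $Y_i$.
- A line of level $r+1$ is contained in $Y_r$.

So for $1\le i\le r$ there are $n_i=qt(st)^{i-1}$ lines of level $i$. There are at most $tn_r$ lines of level $r+1$. Hence $n\le(t+2)n_r$.

**Case 1: $\phi<m$ and $m\ge3$.** Let $h\in\ker N$, and let $h_i$ be the sum of $h$ over the lines of level $i$. Summing $Nh=0$ over $Y_i$ gives $h_1=-qh_0$, and $h_{i+1}=-sh_i$ for $1\le i<r$.

This holds for every $\ell$. So the distance-$r$ matrix $B_r$ of the concurrency graph acts on $\ker N$ as the scalar $(-1)^rqs^{r-1}$. Since $\operatorname{tr}B_r^2=nn_r$,
$$\dim\ker N\le(t+2)t^{2r}\le2m^{6g+1}.$$

Put $\gamma(i)=(-1/t)^i$ for $i\le r$, and $\gamma(r+1)=-\phi\gamma(r)/(m-\phi)$. The matrix $R=(\gamma(\partial(L,L')))$ satisfies $NR=0$.

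For $z\in Z$, let $f_z$ be the difference of the coordinate vectors of two outer lines at $z$. Then $f_z^{\mathsf T}Rf_z=2+2/t$. By Lemma 7.1(b), $f_z^{\mathsf T}Rf_{z'}=0$ for $z\ne z'$. Hence
$$q^g/2\le\operatorname{rank}R\le2m^{6g+1}.$$
This gives $q\le4m^7$, a contradiction.

**Case 2: $\phi=1$ and $m=2$.** The array of $\Gamma$ is $\{2s,s,\dots,s;1,\dots,1,2\}$. By (Q4), we are in (2).

**Case 3: $\phi=m$.** There are no lines of level $r+1$. The concurrency graph is distance-regular with diameter $r$ and array $\{qt,st,\dots,st;1,\dots,1\}$. By (Q3), $r=2$. So this graph is strongly regular with parameters $(1+qt(1+st),\,qt,\,t-1,\,1)$.

The multiplicities of its two nontrivial eigenvalues differ by $|E|/\sqrt\Delta$, where
$$\Delta=t^2+4st,\qquad E=2qt+(n-1)(t-2)=qt^2\,(1+s(t-2)).$$
Thus $\Delta$ divides $E^2$. Modulo $\Delta$ we have $4st\equiv-t^2$, so
$$16E=(4t+4st)\big(4t+4st(t-2)\big)\equiv t^2(4-t)(4+2t-t^2).$$
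If $t\ne4$, the right side is nonzero and has absolute value at most $m^5$. Then $q\le\Delta\le m^{10}$, a contradiction.

So $t=4$ and $\Delta=16q$. Since $E\ne0$, $q$ is a square. The $5$-cliques of the concurrency graph are the sets of lines through a point of $\Gamma$. This is (3). ∎

## 8. Proofs of Theorem B and Corollary C

**Proof of Theorem B.** Put $m=\lceil-\theta_D\rceil$, so that $2\le m\le M$. Since $48^4<3^{15}$, Proposition 2.1 shows that $\Gamma$ is geometric with $\theta_D=-m$. Its lines have $q>k/m\ge M^{40}$ points.

If $r=1$, Theorem A gives (1). Suppose $r\ge2$. Since $2^{33}<3^{21}$, we have $q>2^{33}m^{19}$. So $D=r+1$ by Proposition 7.2, and Proposition 7.3 gives (2) or (3). ∎

**Proof of Corollary C.** The first statement follows from Theorem B and (Q5).

A graph of order $(s,t)$ is locally $(t+1)K_s$ and has $\theta_D\ge-t-1$. Johnson, Grassmann and bilinear forms graphs are locally connected. The graphs in (2) and (3) have $t=1$ and $t=4$ respectively. This proves the second statement, and also the third for $D\ge3$.

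Finally, let $D=2$ and let the order be $(s,2)$, with $c_2=1$. If $a_1=s-1>9$, then $\Gamma$ is geometric by (Q1). Then $c_2=\tau_2\phi_1\ge2$, a contradiction. So $s\le10$, which leaves finitely many graphs. ∎
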